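# Donsker classes remain Donsker under mixing

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the uniform central limit theorem for independent observations implies the sequential uniform central limit theorem for mixing observations, with no entropy or bracketing hypothesis. Under φ-mixing at a logarithmic rate, or ρ- and β-mixing at logarithmic rates, this holds for every class that is Donsker for the marginal law. A class satisfies the theorem for all stationary sequences with summable β-coefficients if and only if it is universal Donsker. In each case a sequential block bootstrap is consistent for every block length ℓ → ∞ with ℓ = o(n).

## 1. Introduction and results

Let $X=(X_i)_{i\in\mathbb Z}$ be strictly stationary, with values in a measurable space $S$ and marginal law $P$. Let $\mathcal F$ be a class of measurable real functions on $S$. All classes are countable, so that suprema are measurable. The sequential empirical process is
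$$Z_n(t,f)=n^{-1/2}\sum_{1\le i\le nt}\big(f(X_i)-Pf\big),\qquad (t,f)\in[0,1]\times\mathcal F .$$
Call $\mathcal F$ *sequentially Donsker for $X$* if $\Gamma(f,g)=\lim_n\operatorname{Cov}(Z_n(1,f),Z_n(1,g))$ exists and $Z_n$ converges weakly in $\ell^\infty([0,1]\times\mathcal F)$ to a tight centred Gaussian process $Z$ with covariance $(s\wedge t)\Gamma(f,g)$. The term *$P$-Donsker* has its usual meaning, which concerns i.i.d. samples from $P$. A class is *universal Donsker* if it is $P$-Donsker for every $P$.

Volgushev and Shao [VS] reduced the asymptotics of many sub-sample statistics to the convergence of $Z_n$ and of its bootstrap version. Their examples include self-normalized statistics, fixed-$b$ subsampling and change-point tests. For independent data, the Donsker property is all that is needed [VW, §§2.9, 2.12]. They point out that much less is known under dependence. Their own criterion assumes equicontinuity of the dependent empirical process in $L^q$ for some $q>2$.

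### Previous results

The best general results for dependent data redo the chaining argument under a complexity hypothesis.

- Under β-mixing, Arcones and Yu [AY] treat VC classes. Doukhan, Massart and Rio [DMR2] treat classes with a finite bracketing integral in a norm adapted to the mixing rate. Rio [R1] treats classes with a finite uniform entropy integral when $\sum\beta(k)<\infty$. Pouzo [Po] gives generic chaining bounds.
- Sequential theorems under bracketing-type conditions are in [DDT, Mo, SS, PN]. Bootstrap theorems for VC or bracketing classes are in [Ra, BK, PN].
- For mixing sequences in Banach spaces, see [De, Sa]. Sharp dependence conditions are known in 2-smooth spaces [Cu, Bi].
- For Harris chains, regeneration reduces the problem to independent cycles [Le, Ch]. General mixing sequences have no such structure.

Entropy conditions are not necessary for the Donsker property. We show that the i.i.d. property itself suffices. To my knowledge, no such transfer principle was known for general mixing sequences.

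### Mixing coefficients

For σ-fields $\mathcal A,\mathcal B$, let $\varphi=\sup|\mathbb P(B\mid A)-\mathbb P(B)|$ and let $\rho$ be the maximal correlation. For finite disjoint families $(A_i)\subset\mathcal A$ and $(B_j)\subset\mathcal B$, with unions $A$ and $B$, put
$$\Sigma=\sum_{i,j}|\mathbb P(A_i\cap B_j)-\mathbb P(A_i)\mathbb P(B_j)|,\qquad s=\mathbb P(A)+\mathbb P(B).$$
Then $\beta=\frac12\sup\Sigma$. We introduce $\kappa=\sup\Sigma/s$. It satisfies
$$\beta\le\kappa\le\min\{1,\ 2\varphi,\ \rho/2+\sqrt\beta\}.\tag{1}$$
The lower bound follows by taking partitions. For the upper bounds, note that $\Sigma\le2\varphi\,\mathbb P(A)$ and
$$\Sigma\le\mathbb P(A\cap B)+\mathbb P(A)\mathbb P(B)\le\min\{s,\ (s^2+\rho s)/2\},$$
and use $\Sigma\le2\beta$ when $s\ge2\sqrt\beta$.

We write $\varphi(k),\rho(k),\beta(k),\kappa(k)$ for the coefficients between $\sigma(X_i:i\le0)$ and $\sigma(X_i:i\ge k)$. They are nonincreasing in $k$.

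### New results

**Theorem 1.** *If $\sum_m\kappa(2^m)^{1/2}<\infty$, then every $P$-Donsker class is sequentially Donsker for $X$. In particular, this holds if*
$$\sum_m\varphi(2^m)^{1/2}<\infty\qquad\text{or}\qquad\sum_m\big(\rho(2^m)^{1/2}+\beta(2^m)^{1/4}\big)<\infty .$$

No condition on the envelope is imposed. The condition on φ is the classical one for a *single* square-integrable function [Ib], and it holds if $\varphi(k)=O((\log k)^{-2-\epsilon})$. The second condition covers Gaussian ARMA processes and all reversible geometrically ergodic Markov chains [Br2, RR]. Section 7 shows that neither ρ-mixing nor β-mixing suffices alone, even at a geometric rate.

Call a measurable $H\ge0$ a *type 2 envelope* of $\mathcal F$ if, for all finite families $z_i\in S$ and $a_i\in\mathbb R$,
$$\mathbb E\sup_{f\in\mathcal F}\Big|\sum_i\varepsilon_ia_if(z_i)\Big|\le\Big(\sum_ia_i^2H(z_i)^2\Big)^{1/2}.\tag{2}$$
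Throughout, the $\varepsilon_i$ are independent random signs, independent of everything else. Let $q_H(u)=\inf\{t\ge0:P(H>t)\le u\}$.

**Theorem 2.** *(a) A class is sequentially Donsker for every stationary sequence with $\sum_k\beta(k)<\infty$ if and only if it is universal Donsker.*

*(b) A $P$-Donsker class with a type 2 envelope $H$ is sequentially Donsker for $X$ if*
$$PH^2<\infty\quad\text{and}\quad\sum_{k\ge1}\int_0^{\beta(k)}q_H(u)^2\,du<\infty .\tag{3}$$

Condition (3) is essentially optimal already for one function [DMR1, Br1]. By Dudley's entropy bound, a class with a finite uniform entropy integral satisfies (2) with a multiple of its envelope. There are universal Donsker classes whose uniform entropy integral diverges [Du2]. Thus (a) removes the entropy hypothesis from Rio's theorem for bounded classes and replaces it by a necessary and sufficient condition.

Under β-mixing alone, arbitrary Donsker classes transfer after a change of measure that depends only on the process.

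**Theorem 3.** *Suppose $\sum_m(2^m\beta(2^m))^{1/3}<\infty$, for instance $\beta(k)=O(k^{-1}(\log k)^{-3-\epsilon})$. Then there is a probability $Q$, equivalent to $P$, such that every $Q$-Donsker class is sequentially Donsker for $X$.*

For the bootstrap, let $P_n$ be the empirical measure. Let $w_{n,1},\dots,w_{n,n}$ be weights that are independent of $X$ but may depend on each other. Put
$$Z_n^w(t,f)=n^{-1/2}\sum_{1\le i\le nt}w_{n,i}\big(f(X_i)-P_nf\big).$$
The bootstrap is *consistent for $\mathcal F$* if $\sup_\Psi|\mathbb E_w\Psi(Z_n^w)-\mathbb E\Psi(Z)|\to0$ in outer probability. Here $\Psi$ ranges over the 1-Lipschitz functions bounded by 1.

**Theorem 4.** *Let $X$ and $\mathcal F$ satisfy the hypotheses of Theorem 1, 2 or 3.*

*(a) Suppose $\sup_{n,i}\mathbb E|w_{n,i}|^q<\infty$ for some $q>2$. If the bootstrap is consistent for every finite subclass, it is consistent for $\mathcal F$. The same is true with $t$ fixed at 1.*

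*(b) Suppose the weights are constant on consecutive blocks of length $\ell_n$, with independent random signs as values. Then the bootstrap is consistent for $\mathcal F$ whenever $\ell_n\to\infty$ and $\ell_n/n\to0$.*

The proofs show that $t\mapsto Z(t,\cdot)$ is continuous in $\ell^\infty(\mathcal F)$. Hence the hypotheses (W′) and (A1′) of [VS] hold for all these classes.

**Corollary 5.** *Let the $X_i$ be centred, with values in a separable Banach space $\mathbb B$. Then $n^{-1/2}\sum_{1\le i\le nt}X_i$ converges weakly in the uniform norm to a $\mathbb B$-valued Brownian motion in either of these cases:*

1. *$\mathbb B$ is arbitrary, independent copies of $X_0$ satisfy the central limit theorem, and $\sum_m\kappa(2^m)^{1/2}<\infty$.*
2. *$\mathbb B$ has type 2 and (3) holds with $H=\|\cdot\|$.*

To deduce this, take for $\mathcal F$ a countable norming subset of the dual unit ball. In case 2, a multiple of the norm satisfies (2), and $\mathcal F$ is $P$-Donsker by [HP].

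## 2. The block approximation

For $Y_i$ i.i.d. with law $P$ and a class $\mathcal G$, put
$$R_N(P,\mathcal G)=\mathbb E\sup_{g\in\mathcal G}\Big|\sum_{i=1}^N(g(Y_i)-Pg)\Big|,\qquad\Lambda(P,\mathcal G)=\sup_N\frac{R_N(P,\mathcal G)}{\sqrt N}.$$
By Jensen's inequality, $R_N$ is nondecreasing in $N$. Every $P$-Donsker class has the following property [VW, §2.3].

**(D)** $\mathcal F\subset L^2(P)$, $\Lambda(P,\mathcal F)<\infty$, and for every $\delta>0$ there is a map $\pi:\mathcal F\to\mathcal F$ with finite range such that
$$\limsup_NN^{-1/2}R_N(P,\{f-\pi f:f\in\mathcal F\})<\delta .$$

Fix a finite $\mathcal F'\subset\mathcal F$. For a finite sequence $y=(y_i)$ in $\mathbb R^{\mathcal F'}$, let
$$\|y\|_*=\max_k\|y_1+\dots+y_k\|_\infty .$$
Inserting or deleting zero entries does not change this norm. Let $\mathcal W(Y,Y')$ be the infimum of $\mathbb E\|Y-Y'\|_*$ over all couplings.

A *sample* of length $n$ is a sequence $\xi$ distributed as $\big((f(X_{t_i})-Pf)_{f\in\mathcal F'}\big)_{i\le n}$ for some times $t_1<\dots<t_n$. Let $\xi^{[L]}$ be obtained by cutting $\xi$ into consecutive blocks of length $L$, the last possibly shorter, and making the blocks independent without changing their laws.

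**Proposition 6.** *Under the hypotheses of Theorem 1, 2(b) or 3, there are numbers $\eta(L)\to0$ such that, for every finite $\mathcal F'\subset\mathcal F$ and every sample $\xi$ of any length $n$,*
$$\mathcal W(\xi,\xi^{[L]})\le\eta(L)\sqrt n .$$

The point is that $L$ does not grow with $n$. For fixed $L$, the triangle inequality reduces everything to the i.i.d. case. We prove the proposition in Sections 3–5 and deduce the theorems in Section 6.

We use symmetrization, Lévy's inequality and the contraction principle freely [LT]. If $Y$ is a concatenation of $N$ independent samples of length at most $L$, then
$$\mathbb E\|Y\|_*\le4L\,R_N(P,\mathcal F').\tag{4}$$
Indeed, splitting $Y$ according to position within the blocks gives $L$ i.i.d. sequences of length at most $N$. Symmetrization and Lévy's inequality bound each by $4R_N$.

Write $Y\preceq_cU$ if $\mathbb P(Y\in A)\le c\,\mathbb P(U\in A)$ for all Borel sets $A$ not containing $0$.

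**Lemma 7 (thinning).** *In a finite-dimensional normed space, let $Y_1,\dots,Y_N$ be independent, and let $U_1,\dots,U_N$ be independent and centred. Suppose $Y_j\preceq_cU_j$ with $c>0$. Let $M=\lceil c\rceil$, and let $\chi_j$ be independent Bernoulli$(c/M)$ variables, independent of $(U_j)$. Then*
$$\mathbb E\Big\|\sum\varepsilon_jY_j\Big\|\le2M\,\mathbb E\Big\|\sum\chi_jU_j\Big\| .$$

*Proof.* Assigning each $Y_j$ at random to one of $M$ groups reduces the claim to $c\le1$. Off $0$, the law of $Y_j$ has a density $r_j\le1$ with respect to $c$ times the law of $U_j$. So $Y_j$ is distributed as $\chi_j'\chi_jU_j$, where $\chi_j'$ is conditionally Bernoulli$(r_j(U_j))$. The contraction principle removes the $\chi'_j$. Removing the signs costs a factor 2. ∎

## 3. Proposition 6 under the hypothesis of Theorem 1

We need a coupling to independence in which everything that is changed has a law dominated by a small multiple of a marginal law. This is achieved by changing sometimes the past and sometimes the future.

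**Lemma 8.** *Let $U,V$ take finitely many values in a vector space, and suppose $\kappa(\sigma(U),\sigma(V))\le\kappa$. Then $(U,V)$ can be coupled with a pair $(U',V')$ of independent vectors having the same marginals, so that*
$$U+V-U'-V'=\sum_{i=1}^8\pm Y_i .$$
*Here the signs are fixed, and each $Y_i$ satisfies $Y_i\preceq_\kappa U$ or $Y_i\preceq_\kappa V$.*

*Proof.* Let $p,q$ be the marginal laws, on value sets $\mathcal U,\mathcal V$ that we regard as disjoint. Put $d(u,v)=\mathbb P(U=u,V=v)-p(u)q(v)$. By assumption,
$$\sum_{A\times B}|d|\le\kappa\,(p(A)+q(B))\qquad(A\subset\mathcal U,\ B\subset\mathcal V).$$
Consider sending the mass $|d(u,v)|$ of each pair to its two members, where $u$ has capacity $\kappa p(u)$ and $v$ has capacity $\kappa q(v)$. Every set of pairs lies in the product of its projections, so the displayed inequality gives Hall's condition. By the max-flow min-cut theorem, there is $\theta(u,v)\in[0,1]$ with
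$$\sum_v\theta|d|\le\kappa p(u),\qquad\sum_u(1-\theta)|d|\le\kappa q(v).$$

In a pair $(u,v)$, call $u$ *light* and $v$ *heavy* with probability $\theta(u,v)$, and do the reverse otherwise. Let $\lambda_\pm$ and $\nu_\pm$ be the distributions of the light and heavy members under the positive and negative parts $d_\pm$. These are measures on $\mathcal U\sqcup\mathcal V$, and $\lambda_++\lambda_-\le\kappa(p+q)$.

Since $d_+$ and $d_-$ have the same marginals, $\lambda_++\nu_+=\lambda_-+\nu_-$. Hence also
$$|\nu_+-\nu_-|\le\kappa(p+q).$$

Let $b$ be the common mass of $d_\pm$. With probability $1-b$, draw $(U,V)=(U',V')$ from the normalized common part of the joint law and the product law. On the remaining event, draw labelled pairs from $d_+/b$ and $d_-/b$, coupling their heavy members maximally.

Equal heavy members cancel in $U+V-U'-V'$. What remains consists of the two light members, with distributions $\lambda_\pm$, and the two unmatched heavy members, with distributions $(\nu_+-\nu_-)_\pm$. Each of these four measures is at most $\kappa(p+q)$. Split each term according to whether it lies in $\mathcal U$ or in $\mathcal V$. ∎

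We now run the dyadic recursion that Ibragimov [Ib] used for variances, on expected suprema instead.

We may assume that the functions in $\mathcal F'$ take finitely many values. Indeed, replace them by conditional expectations with respect to finite σ-fields increasing to $\sigma(\mathcal F')$. This does not increase $R_N$, and the approximations converge in $L^1(P)$.

Write $\Lambda=\Lambda(P,\mathcal F)$. Let $A(L)$ be the least constant such that
$$\mathbb E\|Y\|_*\le A(L)\sqrt{NL}$$
for all $N$ and all concatenations $Y$ of $N$ independent samples of length at most $L$. By (4), $A(L)\le4\sqrt L\,\Lambda$.

Let $Y$ be a concatenation of $N$ independent samples of length at most $2L$. Form $Y'$ by making the first $L$ entries of each sample independent of its remaining entries. Put
$$g=\lceil L^{1/4}\rceil,\qquad\gamma(L)=16L^{-1/4}+32\,\kappa(g)^{1/2}.$$
We claim that
$$\mathcal W(Y,Y')\le\gamma(L)\,(A(L)+\Lambda)\sqrt{NL}.\tag{5}$$

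In both $Y$ and $Y'$, set the entries $L+1,\dots,L+g$ of each sample to zero. By (4), the total cost is at most $8g\Lambda\sqrt N\le16L^{-1/4}\Lambda\sqrt{NL}$.

Let $U_j,V_j$ be the two remaining parts of the $j$th sample, padded with zeros to the full length. Their κ-coefficient is at most $\kappa(g)\le1$. Apply Lemma 8 independently for each $j$. The differences $U_j+V_j-U_j'-V_j'$ are independent and centred.

Symmetrization and Lemma 7 bound the expected norm of their sum by $2\cdot8\cdot2$ times the largest of eight quantities $\mathbb E\|\sum\chi_jT_j\|_*$, where each $T_j$ is $U_j$ or $V_j$. Conditioning on $(\chi_j)$ gives
$$\mathbb E\Big\|\sum\chi_jT_j\Big\|_*\le A(L)\,\mathbb E\Big(L\sum\chi_j\Big)^{1/2}\le A(L)\sqrt{\kappa(g)NL}.$$
This proves (5).

Since $\mathbb E\|Y'\|_*\le A(L)\sqrt{2NL}$, it follows that
$$A(2L)+\Lambda\le(1+\gamma(L))(A(L)+\Lambda).$$
The function $\gamma$ is nonincreasing, and $\sum_m\gamma(2^m)<\infty$ because $\kappa(\lceil2^{m/4}\rceil)\le\kappa(2^{\lfloor m/4\rfloor})$. Also $A(L)\le\sqrt2A(2^m)$ when $L\le2^m<2L$. Therefore $A(L)+\Lambda\le K\Lambda$ for all $L$, where $K$ depends only on $\sum_m\kappa(2^m)^{1/2}$.

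If $L<n$, then $N=\lceil n/(2L)\rceil$ satisfies $NL\le n$. So (5) gives $\mathcal W(\xi^{[2L]},\xi^{[L]})\le K\Lambda\gamma(L)\sqrt n$. If $L\ge n$, then $\xi^{[L]}=\xi$. Proposition 6 follows with
$$\eta(L)=K\Lambda\sum_{j\ge0}\gamma(2^jL).\qquad∎$$

The bound on $A(n)$ also gives a dimension-free maximal inequality, with no loss of effective sample size:
$$\mathbb E\sup_{t,f}|Z_n(t,f)|\le K\,\Lambda(P,\mathcal F).$$

## 4. A cascade of couplings, and the case of Theorem 3

We use the maximal coupling theorem of Goldstein and Berbee ([Go, Be]; see [R2, Chapter 5]).

> Let $U,V_1,\dots,V_m$ be random vectors. On an extension of the probability space there is a copy $(V_i')$ of $(V_i)$, independent of $U$, such that for every $k$
> $$\mathbb P(V_i\ne V_i'\text{ for some }i\ge k)=\beta\big(\sigma(U),\sigma(V_k,\dots,V_m)\big).$$

Assume $L<n$. Let $e(z)=(f(z)-c_f)_{f\in\mathcal F'}$ and $x_i=e(X_{t_i})$. The constants $c_f$ cancel in differences and will be chosen later. Append zeros to $x$ so that its length is $2^JL<2n$. A *node of level $l$*, for $1\le l\le J$, is one of the consecutive index blocks of length $2^lL$.

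Put $x^{(J)}=x$. To obtain $x^{(l-1)}$ from $x^{(l)}$, apply the coupling theorem inside each node of level $l$, with independent randomizations. Keep the left half of the node, and replace the right half by its copy. Inductively, $x^{(l)}$ has independent blocks of length $2^lL$ with their original laws.

For a node $v$ of level $l$, let $\Delta_v$ equal $x^{(l)}-x^{(l-1)}$ on $v$ and zero elsewhere. Then
$$\mathcal W(\xi,\xi^{[L]})\le\mathbb E\Big\|\sum_v\Delta_v\Big\|_* .\tag{6}$$
The construction has two properties.

- **(C1)** $\Delta_v$ is centred and vanishes on the left half of $v$. Let $E_{v,k}$ be the event that it is nonzero at some position $\ge k$ of the right half. Then $\mathbb P(E_{v,k})\le\beta(k)$.
- **(C2)** As $v$ ranges over the nodes of one level, the families $(\Delta_u)_{u\subseteq v}$ are independent.

### Proposition 6 under the hypothesis of Theorem 3

Consider the joint law of $(X_i)_{i\le-k}$ and $(X_i)_{i\ge0}$, minus the product of their laws. Let $\mu_k$ be the $X_0$-marginal of the total variation measure of this difference. Then $\mu_k$ has mass $2\beta(k)$, and $\mu_{k+1}\le\mu_k\le2P$.

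Put $b_m=(2^m\beta(2^m))^{1/3}$ and $c=1+\sum_{m\ge0}b_m$. Define
$$Q=\frac1c\Big(P+\sum_{m:\,b_m>0}b_m\frac{\mu_{2^m}}{2\beta(2^m)}\Big).$$
This is a probability equivalent to $P$. For $2^m\le k<2^{m+1}$ we have $\mu_k\le c_kQ$ with $c_k=2c\,b_m^22^{-m}$. The $c_k$ are bounded, and $\sum_k\sqrt{c_k/k}<\infty$.

Let $\mathcal F$ be $Q$-Donsker, and take $c_f=Qf$. Since $P\le cQ$, symmetrization and Lemma 7 give $R_N(P,\mathcal G)\le4\lceil c\rceil R_N(Q,\mathcal G)$ for every class $\mathcal G\subset L^1(Q)$. So (D) holds for $P$.

The coupling of $(U,V_k,\dots,V_m)$ with $(U,V_k',\dots,V_m')$ is maximal. Hence their laws, restricted to the event where they differ, are the positive and negative parts of the difference of their laws. Total variation measures can only decrease under measurable maps. Consequently, the $k$th entry of the right half of $\Delta_v$ is a difference of two vectors, each of which is $\preceq_{c_k}e(Y)$ with $Y\sim Q$.

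For fixed $l$ and $k$, these entries are independent and centred, and there are at most $2n/(2^lL)$ of them. By symmetrization, Lemma 7 and Lévy's inequality, their contribution to (6) is at most
$$C\Lambda(Q,\mathcal F)\sqrt{c_kn/(2^lL)},$$
where $C$ depends only on $\sup_kc_k$. Summing over $l\ge1$ and $k\le2^lL$ gives Proposition 6 with
$$\eta(L)=C'\Lambda(Q,\mathcal F)\sum_{k\ge1}\sqrt{c_k/\max(k,L)}.$$
This tends to zero by dominated convergence. ∎

## 5. The case of Theorem 2

For a constant envelope, the triangle inequality over the levels in (6) would require $\sum_m(2^m\beta(2^m))^{1/2}<\infty$. To reach $\sum_m2^m\beta(2^m)<\infty$, we must add the levels in squares, although they are dependent. We do this by dominating them, in the convex order, by independent vectors.

### 5.1 Part (a) follows from part (b)

Necessity in (a) follows by taking i.i.d. sequences. Conversely, let $\mathcal F$ be universal Donsker. Subtracting constants, we may assume that all $f\in\mathcal F$ vanish at a point $z_0$. It suffices to show that (2) holds with a constant $H$. This link with type 2 goes back to Zinn [Zi].

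Suppose it fails. Then for each $j\ge1$ there is a finite family with $\sum a_i^2=1$ for which the left side of (2) is at least $4^j$. Let $P^{(j)}=\sum a_i^2\delta_{z_i}$ and
$$P'=\tfrac12\delta_{z_0}+\sum_{j\ge1}2^{-j-1}P^{(j)} .$$
For $f$ in the span of $\mathcal F$, Cauchy–Schwarz gives $\operatorname{Var}_{P'}f\ge\frac12P'f^2\ge2^{-j-2}P^{(j)}f^2$.

Apply Anderson's inequality and the comparison of Gaussian with Rademacher averages. The $P'$-Brownian bridge on $\mathcal F$ then has expected supremum norm at least $\sqrt{2/\pi}\,2^{-j/2-1}4^j$ for every $j$. This contradicts the $P'$-Donsker property. ∎

### 5.2 A convex-order lemma

Let $Y$ be a random vector in a finite-dimensional space with norm $|\cdot|$. Write $\|Y\|_r=(\mathbb E|Y|^r)^{1/r}$. On an atomless probability space, put
$$\|Y\|_{(p)}=\sup_{\mathbb P(A)\le p}\|Y1_A\|_2 .$$
This is subadditive in $Y$, and
$$\sqrt p\,\|Y\|_2\le\|Y\|_{(p)}\le\min\{\|Y\|_2,\ p^{1/4}\|Y\|_4\}.$$
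Write $Y\le_{cx}Y'$ if $\mathbb E\Phi(Y)\le\mathbb E\Phi(Y')$ for all convex Lipschitz $\Phi$. This order is preserved by adding an independent integrable vector to both sides.

**Lemma 9.** *Let $U,D$ be centred and square-integrable, with arbitrary dependence, and suppose $\mathbb P(D\ne0)\le p$. Then there is a symmetric $W$, independent of $U$, such that*
$$U+D\le_{cx}U+W,\qquad\|W\|_2\le3\|D\|_2+9\|U\|_{(p)} .$$

*Proof.* Let $A=\{D\ne0\}$. We may assume $p=\mathbb P(A)>0$. Put $m=\mathbb E[U\mid A]$.

Let the law of $V$ be the equal mixture of the law of $U$ and the conditional law of $U+D$ given $A$. Let $\chi$ be Bernoulli$(p)$. Take $U,V,\chi,\varepsilon$ independent, and define
$$W=\chi\varepsilon\,(4V-3m).$$

Both $U+D$ and $U+W$ are centred. After subtracting an affine function, we may therefore assume $\Phi\ge0=\Phi(m)$. Then
$$\mathbb E\Phi(U+D)\le\mathbb E\Phi(U)+p\,\mathbb E[\Phi(U+D)\mid A].$$
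Convexity gives $\Phi(4V-3m)\ge4\Phi(V)$. Use Jensen's inequality to remove $U$ on $\{\chi=1\}$, and discard the nonnegative term with $\varepsilon=-1$. This gives
$$\mathbb E\Phi(U+W)\ge(1-p)\mathbb E\Phi(U)+2p\,\mathbb E\Phi(V)=\mathbb E\Phi(U)+p\,\mathbb E[\Phi(U+D)\mid A],$$
which proves the ordering.

The norm bound follows from $\sqrt p\,|m|\le\|U\|_{(p)}$ and $\sqrt{2p}\,\|V\|_2\le2\|U\|_{(p)}+\|D\|_2$. ∎

### 5.3 Proposition 6 under the hypothesis of Theorem 2(b)

The case $PH^2=0$ is trivial, so rescale to $PH^2=1$. Use the cascade of Section 4 with $c_f=0$. Below, $C$ denotes absolute constants.

**Step 1: a norm.** On the span of the vectors $e(z)$, define
$$|y|=\inf\Big\{\sum|a_j|H(z_j):y=\sum a_je(z_j)\Big\}.$$
Then $\|y\|_\infty\le|y|$ by (2), and $|e(z)|\le H(z)$. For a sequence, let $|\cdot|$ be the sum of the norms of its entries. For any sequences $y_v$ of a common length,
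$$\mathbb E\Big\|\sum_v\varepsilon_vy_v\Big\|_*\le2\Big(\sum_v|y_v|^2\Big)^{1/2}.\tag{7}$$

To see this, take $s_v>|y_v|$. Then $y_v$ is a convex combination of sequences with at most one nonzero entry, of the form $ae(z)$ with $|a|H(z)\le s_v$. The left side of (7) is convex in each $y_v$, so it suffices to treat such sequences. Order them by the position of their nonzero entry, and apply Lévy's inequality and (2). Finally let $s_v\downarrow|y_v|$.

**Step 2: windows.** Put
$$G(p)=\int_0^pq_H(u)^2\,du,\qquad\tau(y)=\int_y^\infty G\big(\beta(\lfloor s\rfloor+1)\big)\,ds,\qquad B=\tau(0).$$
By (3), $B<\infty$. Since $q_H$ is nonincreasing and $G(1)=1$, we have $G(p)\ge p$.

Fix an integer $r\ge0$ and put $h_l=2^{l-1-r}L$. For $v$ of level $l$, let $D_v$ be the part of $\Delta_v$ at the positions $k\in(h_l/2,h_l]$ of its right half. Summing these parts over $r$ recovers $\Delta_v$. If $h_l<1$ then $D_v=0$, so from now on we consider only levels with $h_l\ge1$.

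Set
$$p_l=\beta(\lfloor h_l/2\rfloor+1),\qquad a_l^2=h_lG(p_l).$$
Comparison with the integrals over the intervals $[h_l/4,h_l/2]$ gives
$$\sum_la_l^2\le4\tau(2^{-r-2}L),\qquad p_l\le G(p_l)\le4B/h_l .\tag{8}$$

By (C1), $\mathbb P(D_v\ne0)\le p_l$. Moreover, $|D_v|$ is bounded by a sum of at most $2h_l$ nonnegative variables, each stochastically dominated by $H(X_0)$. Hence
$$\|D_v\|_2\le2h_l\sqrt{G(p_l)}=2\sqrt{h_l}\,a_l .\tag{9}$$

**Step 3: the descendants of a node.** Let $v$ have level $l$, and put $U_v=\sum_{u\subsetneq v}D_u$. We claim that
$$\|U_v\|_{(p_l)}\le C(1+B)\sqrt{h_l}\,\sum_{j\le l}2^{(j-l)/4}a_j .\tag{10}$$

We may assume $p_l>0$. We have $|U_v|\le\sum_{j<l}T_j$, where $T_j$ is the sum of $|D_u|$ over the $h_l/h_j$ nodes $u\subset v$ of level $j$. By (C2), the terms of $T_j$ are independent.

First consider the means. By Cauchy–Schwarz, (8) and (9),
$$\mathbb ET_j\le2h_l\sqrt{p_jG(p_j)}\le8Bh_l/h_j .$$
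Since $\sum_j1/h_j\le2$, the means contribute at most $16B\sqrt{p_l}\,h_l\le16B\sqrt{h_l}\,a_l$ to the left side of (10).

Next consider the fluctuations. Let $M=q_H(p_l)$, so that
$$p_lM^2\le G(p_l),\qquad P(H-M)_+^2\le G(p_l).$$
With $b=2h_jM$, write $T_j-\mathbb ET_j=S_j+S_j'$. Here $S_j$ is the centred sum of the variables $|D_u|\wedge b$, and $S_j'$ is the centred sum of the variables $(|D_u|-b)_+$.

We have $\|(|D_u|-b)_+\|_2\le2h_j\sqrt{G(p_l)}$. By independence,
$$\|S_j'\|_{(p_l)}\le\|S'_j\|_2\le2\sqrt{h_j}\,a_l .$$

By (9), the standard deviation of $S_j$ is at most $\sigma=2\sqrt{h_l}\,a_j$. Its summands are bounded by $b$, so $\mathbb ES_j^4\le3\sigma^4+b^2\sigma^2$. Using $\sqrt{p_l}\,b\le2h_ja_l/\sqrt{h_l}$, we get
$$\|S_j\|_{(p_l)}\le2p_l^{1/4}\sigma+(\sqrt{p_l}\,b\sigma)^{1/2}\le4p_l^{1/4}\sqrt{h_l}\,a_j+\sqrt{h_j}\,(a_j+a_l).$$

Finally, $h_j=2^{j-l}h_l$, and $p_l\le4B\,2^{j-l}$ by (8) because $h_j\ge1$. Summing over $j$ proves (10).

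**Step 4: domination by independent vectors.** Apply Lemma 9 to each pair $(U_v,D_v)$. Take the resulting symmetric vectors $W_v$ to be mutually independent. By (C2), $U_v$ is the sum of two independent vectors, namely the totals over the two subtrees below $v$. Induction on the level therefore gives
$$\sum_{u\subseteq v}D_u\le_{cx}\sum_{u\subseteq v}W_u .$$

By (9) and (10), $\|W_v\|_2$ satisfies the bound in (10) with a larger constant. There are at most $2^{-r}n/h_l$ nodes of level $l$. Now (7), Young's convolution inequality and (8) give
$$\mathbb E\Big\|\sum_vD_v\Big\|_*\le2\Big(\sum_v\|W_v\|_2^2\Big)^{1/2}\le C(1+B)\sqrt{2^{-r}n\,\tau(2^{-r-2}L)} .$$
Summing over $r$ in (6) proves Proposition 6 with
$$\eta(L)=C(1+B)\sum_{r\ge0}2^{-r/2}\,\tau(2^{-r-2}L)^{1/2}.$$
This tends to zero by dominated convergence. ∎

## 6. The limit theorems

In all three cases we now have (D) and Proposition 6.

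### Proof of Theorems 1, 2(b) and 3

**Finite classes.** Let $\mathcal F'$ be finite and take $t_i=i$. For fixed $L$, apply Donsker's theorem to the i.i.d. blocks of $\xi^{[L]}$. Incomplete blocks are negligible because $\mathcal F'\subset L^2(P)$. So the normalized partial sums converge to a Brownian motion $Z^L$ with covariance matrix
$$\Gamma_L=L^{-1}\operatorname{Cov}(\xi_1+\dots+\xi_L).$$

Let $d$ be the bounded Lipschitz distance. Proposition 6 gives $\limsup_nd(Z_n,Z^L)\le\eta(L)$, and hence $d(Z^L,Z^{L'})\le\eta(L)+\eta(L')$. The laws $N(0,\Gamma_L)$ therefore form a Cauchy sequence, so $\Gamma_L$ converges to some $\Gamma$. It follows that $Z_n$, restricted to $\mathcal F'$, converges to Brownian motion with covariance $\Gamma$.

**Uniform approximation.** We claim that for every $\epsilon>0$ there are a finite-range map $\pi$ and a constant $c$ with the following property. With $\mathcal G=\{f-\pi f:f\in\mathcal F\}$, every finite $I\subset\mathbb Z$ satisfies
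$$\mathbb E\max_k\sup_{g\in\mathcal G}\Big|\sum_{i\in I,\ i\le k}(g(X_i)-Pg)\Big|\le\epsilon\sqrt{|I|}+c .\tag{11}$$

Restrict $f$ to a finite $\mathcal F'\supset\pi(\mathcal F)$. The left side is then the expectation of a function of the sample that is 2-Lipschitz for $\|\cdot\|_*$. Put $n=|I|$. By Proposition 6, inequality (4) applied to $\mathcal G$, and monotone convergence, the left side of (11) is at most
$$2\eta(L)\sqrt n+4L\,R_n(P,\mathcal G).$$
Choose $L$ with $2\eta(L)\le\epsilon/2$. Then choose $\pi$ by (D) with $\delta=\epsilon/(8L)$. This proves (11).

Write $Z_n^\pi(t,f)=Z_n(t,\pi f)$. By (11), $\limsup_n\mathbb E\|Z_n-Z_n^\pi\|_\infty\le\epsilon$, and $Z_n^\pi$ converges by the first step. Thus $Z_n$ is asymptotically tight, and it converges weakly to a tight Gaussian process $Z$ [VW, Theorems 1.5.4 and 1.5.6].

Also $\mathbb E\|Z-Z^\pi\|_\infty\le\epsilon$. Since $\epsilon$ is arbitrary, $t\mapsto Z(t,\cdot)$ is almost surely continuous. ∎

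### Proof of Theorem 4

(a) We use the layer-cake argument of the i.i.d. multiplier inequality [VW, §2.9]. Write $w_i=w_{n,i}$ and $M=\sup_{n,i}\mathbb E|w_{n,i}|^q$. For $g\in\mathcal G$,
$$Z_n^w(t,g)=n^{-1/2}\sum_{i\le nt}w_i(g(X_i)-Pg)-\Big(n^{-1}\sum_{i\le nt}w_i\Big)Z_n(1,g).$$
By (11), the second term has expected supremum at most $M^{1/q}(\epsilon+c/\sqrt n)$.

In the first term, write $w_i=\int_0^\infty(1_{\{w_i>s\}}-1_{\{w_i<-s\}})\,ds$. Condition on the weights and apply (11) to each nonempty level set. The expected supremum is at most
$$2\epsilon\int_0^\infty\min(1,Ms^{-q})^{1/2}\,ds+2c\,n^{-1/2}(nM)^{1/q}.$$
Since $q>2$, we obtain $\limsup_n\mathbb E\|Z_n^w-(Z_n^w)^\pi\|_\infty\le C_{M,q}\,\epsilon$.

Combine this with $\mathbb E\|Z-Z^\pi\|_\infty\le\epsilon$ and with consistency for the finite class $\pi(\mathcal F)$. Then let $\epsilon\to0$. The argument for $t=1$ is identical.

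(b) By (a), we may take $\mathcal F$ finite. Write $\ell=\ell_n$. Since $\max_k|\sum_{i\le k}w_i|=O_{\mathbb P}(\sqrt{n\ell})$, replacing $P_n$ by $P$ changes $Z_n^w$ by $o_{\mathbb P}(1)$.

Let $V_j$ be $\ell^{-1/2}$ times the sum of the $\xi_i$ over the $j$th block. The process $Z_n$ has a continuous limit and $\ell/n\to0$, so its largest oscillation within a block tends to zero in probability. It therefore suffices to treat
$$\sqrt{\ell/n}\sum_{j\le nt/\ell}\varepsilon_jV_j,$$
and the largest summand here tends to zero in probability.

We know that $V_1$ converges in law to $N(0,\Gamma)$ and that $\operatorname{Cov}V_1\to\Gamma$. So the variables $\|V_1\|^2$ are uniformly integrable. Bounded functions of nonadjacent blocks have covariance $O(\beta(\ell))$. Apart from the trivial case $PH^2=0$, each of our hypotheses implies $\beta(\ell)\to0$; for Theorem 1, use (1). Truncation and Chebyshev's inequality now give, for each $t$,
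$$\frac\ell n\sum_{j\le nt/\ell}V_jV_j^{\mathsf T}\to t\,\Gamma\quad\text{in probability.}$$

Every subsequence has a further subsequence along which, almost surely, this holds for all rational $t$ and the largest summand tends to zero. Along it, apply the invariance principle for triangular arrays of independent variables, conditionally on $X$. ∎

## 7. Two counterexamples

**Geometric ρ-mixing is not enough.** Let $X_i=(X_i^j)_{j\ge2}$ have independent coordinates, each a stationary two-state chain. At each step, coordinate $j$ is kept with probability $1/2$ and is otherwise redrawn from Bernoulli$(1/j)$. This chain is reversible, with $\rho(k)=2^{-k}$.

The coordinate functions form a $P$-Donsker class, because a sequence of sets with $\sum_jP(C_j)^2<\infty$ is Donsker [Du1, §2]. However,
$$\mathbb P(X_1^j=\dots=X_n^j=1)\ge2^{-n}/j .$$
By Borel–Cantelli, this event occurs for infinitely many $j$. So $\sup_f|P_nf-Pf|=1$ almost surely for every $n$. In particular, Theorem 1 has no analogue under geometric strong mixing.

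**Geometric β-mixing is not enough.** Let $S$ be the disjoint union of sets $S_m$, $m\ge1$, with $|S_m|=\lceil2^m/m^3\rceil$. Let $P$ spread mass $2^{-m}$ uniformly on $S_m$. Write $p_z=P\{z\}$, and $m(z)=m$ for $z\in S_m$. Then
$$\sum_z\sqrt{p_z}<\infty,\qquad\sum_z\sqrt{m(z)p_z}=\infty .$$
By the first relation and the Borisov–Durst theorem [Du3], the indicators of finite subsets of $S$ form a $P$-Donsker class.

Draw i.i.d. labels with probabilities proportional to $p_z/m(z)$, and hold each label $z$ for $m(z)$ steps. The stationary version of this process has marginal $P$. Its holding times are aperiodic with exponential tails, so $\beta(k)$ decays geometrically.

By the renewal-reward central limit theorem, $Z_n(1,1_{\{z\}})$ has a normal limit with variance at least $m(z)p_z(1-p_z)^2$. A tight Gaussian limit would satisfy
$$\sup_A|Z(1,1_A)|\ge\tfrac12\sum_z|Z(1,1_{\{z\}})| .$$
The right side has infinite expectation, which is impossible. So even for classes of sets, "universal Donsker" in Theorem 2(a) and "$Q$-Donsker" in Theorem 3 cannot be replaced by "$P$-Donsker".

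We do not claim that the mixing rates in Theorems 1 and 3 are optimal.
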